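\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\bF}{\mathbf F}
\newcommand{\bx}{\mathbf x}

\begin{document}
\title{On forms with variables in an arbitrary thin set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F_1,\ldots,F_R$ be integral forms of degree $d\ge2$ in $n$ variables, lying in an explicit Zariski open set. Let $A$ be any set of at least $P^\theta$ integers in $[-P,P]$. Suppose that $n$ is large in terms of $d$, $R$ and $\theta$. We prove that $\bF(\bx)=\mathbf c$ has $O(|A|^{n-Rd})$ solutions in $A^n$, uniformly in $\mathbf c$. This is the bound that Birch's theorem gives for an interval, and it is best possible. For a class of polynomials containing all long sums of products of $d$ variables, we prove the optimal bound for every finite set of complex numbers.
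\end{abstract}

\maketitle

\section{Introduction}

A system of $R$ equations of degree $d$ in $n$ variables is expected to have $O(N^{n-Rd})$ solutions when each variable runs over $\{1,\ldots,N\}$. Birch \cite{Birch} confirmed this, with an asymptotic formula, for non-singular systems in many variables. Cook and Magyar \cite{CM} obtained an analogue for the primes; see Diao and Yamagishi \cite{DY} for recent progress. In both cases the variables run over a set of density $N^{-o(1)}$ whose distribution is well understood.

We ask whether the same upper bound holds for a sparse set about which nothing is known except its size. For $\bF=(F_1,\ldots,F_R)$ and a finite set $A$, put
\[
\mathcal N_{\bF}(A)=\max_{\mathbf c}\#\{\bx\in A^n:\ \bF(\bx)=\mathbf c\}.
\]
For one non-constant polynomial the trivial bound is $O(|A|^{n-1})$. To find the true exponent is the Elekes--Szab\'o problem \cite{ES}. The companion problem of bounding $|\bF(A^n)|$ from below is that of Elekes and R\'onyai \cite{ER}. We determine both exponents for general forms in many variables and sets of integers of polynomial density.

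\begin{theorem}\label{thm1}
Let $d\ge2$, $R\ge1$, $0<\theta\le1$ and $n\ge n_0(d,R,\theta)$. There is a non-empty Zariski open set $\mathcal V$ of $R$-tuples of forms of degree $d$ in $n$ variables with the following property. Suppose that $F_1,\ldots,F_R\in\Z[x_1,\ldots,x_n]$ have degree $d$, and that their leading forms give a point of $\mathcal V$. Then for all $P\ge1$ and all $A\subseteq\Z\cap[-P,P]$ with $|A|\ge P^\theta$, we have
\[
\mathcal N_{\bF}(A)\ll|A|^{n-Rd}\qquad\text{and}\qquad|\bF(A^n)|\gg|A|^{Rd}.
\]
The implied constants depend only on $\bF$ and $\theta$.
\end{theorem}

Both estimates are sharp up to the constant, because $\bF$ takes $O(N^{Rd})$ values on $\{1,\ldots,N\}^n$. No factor $|A|^\varepsilon$ or $\log|A|$ is lost.

Enlarging $A$ to an interval and quoting Birch's theorem gives $O(P^{n-Rd})$, which is worse than trivial once $\theta<1-Rd/n$. The general theorems of Elekes--Szab\'o type apply to all sets and to far more polynomials than ours, but they save a small power. Bays and Breuillard \cite{BB} treated any number of variables, and Chernikov, Peterzil and Starchenko \cite{CPS} obtained the explicit saving $1/11$ over the trivial exponent for $n\ge4$. For real sets and two blocks of $k$ variables, the incidence bound of Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ} gives the exponent $n-2k/(k+1)+\varepsilon$, provided that the solutions contain no large complete bipartite graph.

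Sharp exponents are known for certain special polynomials. Roche-Newton and Rudnev \cite{RR} showed that $(x_1-x_2)(x_3-x_4)=(x_5-x_6)(x_7-x_8)$ has $O(|A|^6\log|A|)$ solutions in any set $A$ of real numbers. Garaev and Konyagin \cite{GK} recently found a form of degree $d$ in $d+2$ variables which takes $\gg|A|^d$ values on every finite $A\subset\C$. Theorem \ref{thm1} appears to be new already for one quadratic form.

Our proof uses the circle method, but an arbitrary set provides neither major arcs nor a Weyl inequality. We estimate instead the measure of the set on which the exponential sum is large. The Szemer\'edi--Trotter theorem gives the correct power of $|A|$ for this measure, with a poor dependence on the level. To repair the dependence, we consider many frequencies at once and distribute the loss over many variables.

Several ingredients are borrowed. Liu and Zhao \cite{LZ} split the variables of a form into blocks and removed arbitrary weights by Cauchy's inequality within a mean value estimate. The use of sum-product information on large spectra follows Bourgain \cite{Bourgain}. Lemma \ref{tuples} is a substitute, for arbitrary sets, for Lovett's positive correlation inequality for multilinear forms \cite{Lovett}. The passage to tuples of frequencies is a form of dependent random choice \cite{FS}.

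We now describe $\mathcal V$. Let $F_1,\ldots,F_R$ have degree $d$, and let $I_1,\ldots,I_d$ be disjoint subsets of $\{1,\ldots,n\}$ with $|I_2|=\cdots=|I_d|=m$. Form the matrix with rows indexed by $(r,i_2,\ldots,i_d)\in\{1,\ldots,R\}\times I_2\times\cdots\times I_d$ and columns indexed by $i_1\in I_1$, whose entry is the coefficient of $x_{i_1}\cdots x_{i_d}$ in $F_r$. We call $\bF$ \emph{$m$-regular} if the rows are linearly independent for some choice of $I_1,\ldots,I_d$. A quadratic form is thus $m$-regular when its matrix has a non-singular $m\times m$ submatrix with disjoint sets of rows and columns.

For a random variable or vector $X$, write $Q(X)=\max_v\PP(X=v)$. The quantitative result behind Theorem \ref{thm1} is the following mean value estimate, in which $\gamma$ may be arbitrarily small.

\begin{theorem}\label{thm2}
Let $d\ge2$, $R\ge1$, $B\ge1$ and $0<\gamma\le1$. There is $m=m(d,R,B,\gamma)$ with the following property. Let $N\ge2$, and let $\bF$ be an $m$-regular system of $R$ polynomials of degree $d$ with integer coefficients of modulus at most $N^B$. Let $x_1,\ldots,x_n$ be independent random integers with $|x_i|\le N^B$ and $Q(x_i)\le1/N$. Then
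\[
\int_{[0,1]^R}\big|\E\,e^{2\pi i\boldsymbol\alpha\cdot\bF(\bx)}\big|^\gamma\,d\boldsymbol\alpha\ll N^{-Rd}.
\]
In particular $Q(\bF(\bx))\ll N^{-Rd}$. The implied constants depend only on $d,R,B,\gamma$.
\end{theorem}

To deduce Theorem \ref{thm1}, take $m=m(d,R,1/\theta,1)$ and let $\mathcal V$ be the set of $m$-regular systems. It is open, and it is non-empty for $n\ge Rm^{d-1}+(d-1)m$. We may suppose that $N=|A|$ exceeds the moduli of the coefficients of $\bF$. With the $x_i$ uniform on $A$, Theorem \ref{thm2} gives the first estimate, and the first implies the second.

Our method gives upper bounds only, it does not cover all non-singular systems, and we have not removed the dependence of $n_0$ on $\theta$. For the following polynomials, however, no condition on $A$ is needed.

\begin{theorem}\label{thm3}
Let $d\ge2$ and $s\ge16^d$, and let $F\in\C[x_1,\ldots,x_n]$ have degree $d$. Suppose that there are distinct variables $x_{i,j}$ $(1\le i\le s,\ 1\le j\le d)$ such that the coefficient of $x_{i_1,1}\cdots x_{i_d,d}$ in $F$ is non-zero precisely when $i_1=\cdots=i_d$. Then $\mathcal N_F(A)\ll_d|A|^{n-d}$ for every finite set $A\subset\C$.
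\end{theorem}

Examples are $\sum_{i\le s}x_{i,1}\cdots x_{i,d}$ and $\sum_{i\le s}(x_{i,1}+\cdots+x_{i,d})^d$.

Section 2 fixes the notation, and Section 3 collects standard tools. In Section 4 we bound level sets of bilinear sums, and in Section 5 we apply these bounds to tuples of frequencies. Section 6 produces the tuples. Theorems \ref{thm2} and \ref{thm3} are proved in Sections 7 and 8.

\section{Notations}

All random numbers and vectors take finitely many values. A prime on a random variable denotes an independent copy, and $\Delta X=X-X'$. Note that $Q(\Delta X)\le Q(X)$. For an index set $I$ we write $\bx_I=(x_i)_{i\in I}$. If $J\subseteq I$, we regard $\C^J$ as a coordinate subspace of $\C^I$. Hyperplanes always pass through the origin.

Let $\Gamma$ be the compact group of all characters of the discrete additive group $\C$. We identify $\Gamma^R$ with the dual of $\C^R$, and denote its Haar probability measure by $\mu$. Thus
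\[
\int\chi(u)\,d\mu(\chi)=\one_{u=0},\qquad Q(X)\le\int|\E\chi(X)|\,d\mu(\chi).
\]
The measure $\mu$ is invariant under linear changes of coordinates in $\C^R$. Restriction of characters to $\Z^R$ carries it to Lebesgue measure on $[0,1]^R$. Proportions of sets of characters, or of tuples of characters, refer to $\mu$ and its powers.

For a complex random variable $Y$, a character $\chi\in\Gamma^R$ and $u\in\C^R$, put
\[
g_Y(\chi,u)=|\E\chi(uY)|^2=\E\chi(u\,\Delta Y)\in[0,1].
\]
We often use the fact that if $Z\le1$ and $\E Z\ge\delta>0$, then $\PP(Z\ge\delta/2)\ge\delta/2$.

\section{Differencing and incidence lemmas}

\begin{lemma}\label{linear}
Let $x_1,\ldots,x_n$ be independent with $Q(x_i)\le1/N$. Any $h$ linear equations with linearly independent linear parts hold simultaneously with probability at most $N^{-h}$.
\end{lemma}

\begin{proof}
Some $h$ of the variables are determined by the others.
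\end{proof}

\begin{lemma}\label{diff}
Let $z_1,\ldots,z_k$ be independent random vectors. Let $T$ be a $k$-linear map to $\C^R$, and let $G$ be a sum of $\C^R$-valued functions, each of which omits at least one of $z_1,\ldots,z_k$. Then
\[
\big|\E\chi\big(T(z_1,\ldots,z_k)+G\big)\big|^{2^k}\le\E\chi\big(T(\Delta z_1,\ldots,\Delta z_k)\big).
\]
The same holds if $T$ and $G$ depend on a further independent random vector, over which both sides are averaged.
\end{lemma}

\begin{proof}
Apply Cauchy's inequality $k$ times, duplicating $z_j$ at the $j$th step. This replaces $T+G$ by its $k$-fold difference, which is $T(\Delta z_1,\ldots,\Delta z_k)$. The last assertion follows by H\"older's inequality.
\end{proof}

We need the Szemer\'edi--Trotter theorem in $\C^2$, due to T\'oth \cite{Toth} and Zahl \cite{Zahl}: for $k\ge2$, the number of complex lines containing at least $k$ of $K$ given points is $O(K^2k^{-3}+Kk^{-1})$. The next lemma is a standard type of consequence, in the spirit of Beck \cite{Beck}. For a complex random variable $X$ with independent copies $X_1,X_2$, define
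\[
p_X(\xi)=\PP(\Delta X_2\ne0,\ \Delta X_1=\xi\,\Delta X_2).
\]

\begin{lemma}\label{slopes}
For every finite $\Xi\subset\C$ we have $\sum_{\xi\in\Xi}p_X(\xi)\ll|\Xi|^{1/2}Q(X)$.
\end{lemma}

\begin{proof}
Let $M=\lfloor1/Q(X)\rfloor$. The law of $X$ is a convex combination of uniform laws on sets of size $M$. We may therefore take each of $X_1,X_1',X_2,X_2'$ to be uniform on such a set. Let $A$ be the union of the four sets, so that $|A|\le4M$. It suffices to show that $O(|\Xi|^{1/2}M^3)$ pairs of distinct points of $A\times A$ span a line with slope in $\Xi$.

A line contains at most $|A|$ points of $A\times A$. Hence the number of lines with slope in $\Xi$ containing between $k$ and $2k$ points is $O(\min(M^4k^{-3},|\Xi|M^2k^{-1}))$. Multiply by $4k^2$ and sum over $k=2,4,8,\ldots$.
\end{proof}

\section{Level sets of bilinear sums}

We begin in one dimension.

\begin{lemma}\label{scalar}
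Let $X,Y$ be independent complex random variables with $Q(X)\le1/M$ and $Q(Y)\le1/N$. For $0<\delta\le1$ we have
\begin{equation}\label{sc1}
\mu\big\{\chi\in\Gamma:\ \E\,\one_{\Delta Y\ne0}\,\chi(\Delta X\Delta Y)\ge\delta\big\}\ll\frac1{\delta^2M^2}+\frac1{\delta^4MN}.
\end{equation}
If $\min(M,N)\ge2/\delta$, then
\begin{equation}\label{sc2}
\mu\big\{\chi\in\Gamma:\ \E\chi(\Delta X\Delta Y)\ge\delta\big\}\ll\frac1{\delta^4MN}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega$ be the set in \eqref{sc1}. Put $L=C\delta^{-2}$ with a large absolute constant $C$, and let $\Xi=\{\xi:p_Y(\xi)>L^2N^{-2}\}$. Then $|\Xi|\le N^2L^{-2}$, so Lemma \ref{slopes} gives $\sum_{\xi\in\Xi}p_Y(\xi)\le\delta^2/2$.

Let $V_1,V_2$ be independent copies of $\Delta Y$, and let $\mathcal G$ be the event that $V_1V_2\ne0$ and $V_2/V_1\notin\Xi$. The function
\[
\chi\longmapsto\E\,\one_{\mathcal G}\,g_X(\chi,V_1)g_X(\chi,V_2)
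\]
is non-negative, and is at least $\delta^2/2$ on $\Omega$. For $v_1v_2\ne0$, orthogonality gives
\[
\int g_X(\chi,v_1)g_X(\chi,v_2)\,d\mu=\PP(v_1\Delta X_1=v_2\Delta X_2)\le M^{-2}+p_X(v_2/v_1).
\]
Consequently
\begin{equation}\label{sc3}
\tfrac12\delta^2\mu(\Omega)\le M^{-2}+\sum_{\xi\notin\Xi}p_Y(\xi)p_X(\xi).
\end{equation}

Let $\Xi_1=\{\xi:p_X(\xi)>L/(MN)\}$. The slopes outside $\Xi_1$ contribute at most $L/(MN)$ to the last sum. Lemma \ref{slopes} shows first that $|\Xi_1|^{1/2}\ll N/L$, and then that $\sum_{\xi\in\Xi_1}p_X(\xi)\ll N/(LM)$. Since $p_Y\le L^2N^{-2}$ outside $\Xi$, the slopes in $\Xi_1$ also contribute $O(L/(MN))$. Now \eqref{sc1} follows from \eqref{sc3}.

For \eqref{sc2} we may assume by symmetry that $M\ge N$. As $\PP(\Delta Y=0)\le\delta/2$, we can apply \eqref{sc1} with $\delta/2$.
\end{proof}

For the rest of this section, $Y$ is a complex random variable with $Q(Y)\le1/N$. For a random vector $U\in\C^R$ independent of $Y$, put
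\[
\beta_U(\chi)=\E\,g_Y(\chi,U)=\E\chi(U\Delta Y).
\]
We wish to gain a factor $N$ in each of the $R$ coordinates.

\begin{lemma}\label{box}
For each $R\ge0$ there is $C_R\ge1$ with the following property. Let $0<\delta\le1/2$, $N\ge\delta^{-C_R}$ and $Q(U)\le1/S$, where $S>0$. Let $W=W_1\times\cdots\times W_R$, where $W_r\subseteq\Gamma$ is closed and $\mu(W_r)\le1/(\delta N)$. Then
\[
\mu\{\chi\in W:\ \beta_U(\chi)\ge\delta\}\le\delta^{-C_R}S^{-1}N^{-R}.
\]
\end{lemma}

\begin{proof}
When $R=0$ we have $S\le1$, and the assertion is trivial. We argue by induction, allowing the exponents $O(1)$ to depend on $R$. Write $U=(\widetilde U,U_R)$ and $\chi=(\psi,\chi_R)$, with $\widetilde U\in\C^{R-1}$ and $\psi\in\Gamma^{R-1}$. Let $w(u)=\PP(\widetilde U=u)$. For $\rho>0$ put
\[
\beta^+_\rho(\chi)=\E\,\one_{w(\widetilde U)\ge\rho}\,g_Y(\chi,U),\qquad
\beta^-_\rho(\chi)=\E\,\one_{w(\widetilde U)\le\rho}\,g_Y(\chi,U).
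\]
Let $\Omega_\rho$ be the set of $\chi\in W$ for which both are at least $\delta/3$.

Suppose that $\chi\in W$ and $\beta_U(\chi)\ge\delta$. Weight the distribution of $w(\widetilde U)$ by $g_Y(\chi,U)$. The values $\rho$ with $\beta^+_\rho(\chi)<\delta/3$ have total weight less than $\delta/3$, and so do those with $\beta^-_\rho(\chi)<\delta/3$. Since $g_Y\le1$, it follows that $\chi\in\Omega_{w(\widetilde U)}$ with probability at least $\delta/3$. By Fubini's theorem, it is enough to prove for each $\rho$ that
\begin{equation}\label{bx1}
\mu(\Omega_\rho)\le\delta^{-O(1)}S^{-1}N^{-R}.
\end{equation}
Put $M=S\rho$ and $\delta_1=\delta^2/18$.

We first bound the projection $\Pi$ of $\Omega_\rho$ to the last coordinate. Let $X_u$ have the law of $U_R$ given $\widetilde U=u$, and put $b_u(\chi_R)=\E\chi_R(\Delta X_u\Delta Y)$. If $w(u)\ge\rho$, then $Q(X_u)\le1/M$. For $\chi\in\Omega_\rho$, Cauchy's inequality in $(\widetilde U,\Delta Y)$ gives
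\[
2\delta_1\le\beta_\rho^+(\chi)^2\le\E\,\one_{w(\widetilde U)\ge\rho}\,b_{\widetilde U}(\chi_R).
\]
Hence
\[
\delta_1\mu(\Pi)\le\max_{w(u)\ge\rho}\mu\{b_u\ge\delta_1\}.
\]
If $M\ge2/\delta_1$ we apply \eqref{sc2}. Otherwise we use $\Pi\subseteq W_R$. In both cases
\begin{equation}\label{bx2}
\mu(\Pi)\le\delta^{-O(1)}(S\rho N)^{-1}.
\end{equation}

Next fix $\chi_R$, and suppose that the fibre $D=\{\psi:(\psi,\chi_R)\in\Omega_\rho\}$ has positive measure. The event $w(\widetilde U)\le\rho$ then has probability at least $\delta/3$. Let $Z$ be $\widetilde U$ conditioned on this event, so that $Q(Z)\le3\rho/\delta$. Average the inequality $\beta_\rho^-\ge\delta/3$ over $D$, and apply Cauchy's inequality in $(U,\Delta Y)$. This removes $\chi_R$, and shows that the mean of $\beta_Z(\psi_1\overline{\psi_2})$ over $\psi_1,\psi_2\in D$ is at least $2\delta_1$. Thus for some $\psi_2$,
\[
\delta_1\mu(D)\le\mu\{\psi\in D\overline{\psi_2}:\ \beta_Z(\psi)\ge\delta_1\}.
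\]
The set on the right lies in a translate of $W_1\times\cdots\times W_{R-1}$. The induction hypothesis gives $\mu(D)\le\delta^{-O(1)}\rho N^{1-R}$. Together with \eqref{bx2}, this proves \eqref{bx1}.
\end{proof}

The set $W$ can be dispensed with when $U$ avoids hyperplanes.

\begin{lemma}\label{vector}
For each $R\ge1$ there is $C_0=C_0(R)\ge1$ with the following property. Let $0<\delta\le1/2$, $N\ge\delta^{-C_0}$ and $Q(U)\le1/S$. Suppose that $\PP(U\in H)\le\delta/4$ for every hyperplane $H\subset\C^R$. Then
\[
\mu\{\chi\in\Gamma^R:\ \beta_U(\chi)\ge\delta\}\le\delta^{-C_0}S^{-1}N^{-R}.
\]
\end{lemma}

\begin{proof}
Let $\Omega$ be the set in question, and let $u_1,\ldots,u_R$ be independent copies of $U$. For $\chi\in\Omega$ we have $\PP(g_Y(\chi,U)\ge\delta/2)\ge\delta/2$. Choosing the vectors in turn, we see that with probability at least $(\delta/4)^R$ they form a basis and satisfy $g_Y(\chi,u_r)\ge\delta/2$ for every $r$. Hence there is a fixed basis for which the set
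\[
W=\{\chi:\ g_Y(\chi,u_r)\ge\delta/2\text{ for }1\le r\le R\}
\]
satisfies $\mu(\Omega\cap W)\ge(\delta/4)^R\mu(\Omega)$. In the coordinates given by this basis, $W$ is the $R$th power of $\{\chi\in\Gamma:|\E\chi(Y)|^2\ge\delta/2\}$. By orthogonality, the latter set has measure at most $2/(\delta N)$. Apply Lemma \ref{box} with $\delta/2$.
\end{proof}

\section{A proposition on common spectra}

Call a finite set $\Theta\subset\C^R$ \emph{$S$-spread} if $|\Theta|\ge S$ and no hyperplane contains more than $N^{-1/4}|\Theta|$ of its elements. It will be important that the constant $C$ below does not depend on the length $t$ of the tuples.

\begin{proposition}\label{prop}
Let $R,D\ge1$. There are $c=c(R)\in(0,1/4]$, $C=C(R)$ and an integer $t=t(R,D)$ such that the following holds when $N$ is large in terms of $R$ and $D$.

Let $Q(Y)\le1/N$, let $\mathcal U\subset\C^R$ satisfy $|\mathcal U|\le N^D$, and let $\Omega\subseteq\Gamma^R$ be closed and of positive measure. Let $S\ge1$ and $\eta,\sigma\in[N^{-c},1]$. Suppose that, for a proportion at least $\sigma$ of the tuples $(\chi_1,\ldots,\chi_t)\in\Omega^t$, the set
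\begin{equation}\label{Theta}
\{u\in\mathcal U:\ g_Y(\chi_\nu,u)\ge\eta\text{ for }1\le\nu\le t\}
\end{equation}
has an $S$-spread subset. Then
\[
\mu(\Omega)\ll_{R,D}\eta^{-C}\sigma^{-1}S^{-1}N^{-R}.
\]
\end{proposition}

\begin{proof}
With $C_0$ as in Lemma \ref{vector}, take $c=1/(20C_0)$, $C=C_0+1$ and $t=\lceil(D+2)/c\rceil$. For each subset of $\mathcal U$ that has an $S$-spread subset, fix one. Choose at random a tuple satisfying the hypothesis, and then choose $U$ uniformly from the fixed subset of \eqref{Theta}. Then $\PP(U\in H)\le N^{-1/4}$ for every hyperplane $H$.

Let $\vartheta(u)$ be the proportion of $\chi\in\Omega$ with $g_Y(\chi,u)\ge\eta$. A vector $u\in\mathcal U$ belongs to \eqref{Theta} for a proportion $\vartheta(u)^t$ of all tuples. Therefore
\[
\PP(U=u)\le\frac{\vartheta(u)^t}{\sigma S}.
\]
In particular
\begin{equation}\label{tail}
\PP\big(\vartheta(U)\le N^{-c}\big)\le N^{D+c-ct}\le\tfrac12.
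\end{equation}
It follows that there is $y\in\{1/2,1/4,\ldots\}$, with $2y>N^{-c}$, such that the event $y<\vartheta(U)\le2y$ has probability at least $y/2$. Let $Z$ be $U$ conditioned on this event. Then
\[
Q(Z)\ll\frac{y^{t-1}}{\sigma S},\qquad\PP(Z\in H)\le4N^{c-1/4}.
\]

The mean of $\beta_Z$ over $\Omega$ is at least $y\eta$. With $\delta=y\eta/2$, we thus have $\delta\mu(\Omega)\le\mu\{\beta_Z\ge\delta\}$. Since $\delta\ge N^{-2c}/4$, the hypotheses of Lemma \ref{vector} hold for large $N$. We obtain
\[
\mu(\Omega)\ll(y\eta)^{-C}y^{t-1}\sigma^{-1}S^{-1}N^{-R}.
\]
This suffices, because $t-1\ge C$.
\end{proof}

\section{Localisation}

Different frequencies may owe their large values to disjoint and rare sets of points. We show that, after passing to smaller blocks of variables, many tuples of frequencies have a common source.

\begin{lemma}\label{oneblock}
Let $z=(z_0,\ldots,z_\ell)$ be a random vector in $V_0\oplus\cdots\oplus V_\ell$ with independent components. Let $K(v)=\E_\psi\psi(v)$ be an average of finitely many additive characters of this space. Suppose that $K\ge0$ and $\E K(\Delta z)\ge\lambda>0$. Then for some $1\le a\le\ell$,
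\[
\PP_{z_a}\Big(\E_{z_a'}K(z_a-z_a')\ge\frac\lambda{4\ell^2}\Big)\ge\tfrac12\lambda^{1/(2\ell)}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal B_a$ be the displayed event, regarded as a set of values of $z_a$, and let $p_a$ be its probability. Put $r_a(\psi)=|\E\,\one_{z_a\notin\mathcal B_a}\psi(z_a)|$. Since $p_a+r_a(\psi)\le1$, we have
\[
|\E_z\psi(z)|\le\prod_{a=1}^\ell(p_a+r_a(\psi))\le\prod_{a=1}^\ell p_a+\sum_{a=1}^\ell r_a(\psi).
\]
As $K$ is non-negative,
\[
\E_\psi r_a(\psi)^2\le\E\,\one_{z_a\notin\mathcal B_a}K(z_a-z_a')\le\frac\lambda{4\ell^2}.
\]
Taking $L^2$ norms in $\psi$, we find that $\lambda^{1/2}\le\prod_ap_a+\frac12\lambda^{1/2}$. The lemma follows.
\end{proof}

Let $d\ge2$, $\ell\ge d$ and $m_0\ge k\ge1$ be integers. Suppose that $\bF$ is $m$-regular with $m=\ell^2m_0$. We may take $|I_1|=Rm^{d-1}$. Let $T:\C^{I_1}\times\cdots\times\C^{I_d}\to\C^R$ be the $d$-linear part of $\bF$ whose coefficients occur in the definition of regularity. For independent $x_1,\ldots,x_n$, put
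\begin{equation}\label{defb}
b(\chi)=\E\chi\big(T(\Delta\bx_{I_1},\ldots,\Delta\bx_{I_d})\big)\in[0,1].
\end{equation}

For $j\ge2$, split $I_j$ into $\ell$ sets $I_{j,a}$ of size $\ell m_0$. By the Laplace expansion of a non-zero minor, there are disjoint sets $I_{1,1},\ldots,I_{1,\ell}\subseteq I_1$ such that the rows indexed by $\{1,\ldots,R\}\times I_{2,a}\times\cdots\times I_{d,a}$ remain independent when restricted to the columns $I_{1,a}$. For $2\le j\le d-1$, split each $I_{j,a}$ further into $\ell$ pieces of size $m_0$. In each $I_{d,a}$, fix a subset of size $k$.

We call $J=(J_1,\ldots,J_d)$ \emph{admissible} if, for some $a$, we have $J_1=I_{1,a}$, each $J_j$ with $2\le j\le d-1$ is a piece of $I_{j,a}$, and $J_d$ is the fixed subset of $I_{d,a}$. There are $\ell^{d-1}$ admissible choices. For each of them,
\begin{equation}\label{rows}
\text{the rows }\{1,\ldots,R\}\times J_2\times\cdots\times J_d\text{ are independent on the columns }J_1.
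\end{equation}
Given $J$, write $\mathbf z=(\bx_{J_1},\ldots,\bx_{J_{d-1}})$. Let $\mathbf e_i$ be the standard basis vectors. For $\mathbf v\in\C^{J_1}\times\cdots\times\C^{J_{d-1}}$, define
\[
f_\chi(\mathbf v)=\E\chi\big(T(\mathbf v,\Delta\bx_{J_d})\big)=\prod_{i\in J_d}g_{x_i}\big(\chi,T(\mathbf v,\mathbf e_i)\big).
\]

\begin{lemma}\label{tuples}
Let $t\ge1$ and $0<\lambda\le1$, and suppose that $\Omega=\{b\ge\lambda\}$ has positive measure. There is an admissible $J$ such that
\[
\E\prod_{\nu=1}^tf_{\chi_\nu}(\Delta\mathbf z)\gg\lambda^{2^dt}
\]
for a proportion $\gg\lambda^{dt/\ell}$ of the tuples in $\Omega^t$. The implied constants depend only on $d,\ell,t$.
\end{lemma}

\begin{proof}
Fix $\chi\in\Omega$ and put $\tau_j=\lambda(4\ell^2)^{-j}$. We apply Lemma \ref{oneblock} to the blocks $j=1,\ldots,d-1$ in turn. Suppose that $J_1,\ldots,J_{j-1}$ and values $z_1,\ldots,z_{j-1}$ of $\bx_{J_1},\ldots,\bx_{J_{j-1}}$ have been chosen. For $v\in\C^{I_j}$ put
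\[
K_j(v)=\E\chi\big(T(z_1-\bx'_{J_1},\ldots,z_{j-1}-\bx'_{J_{j-1}},v,\Delta\bx_{I_{j+1}},\ldots,\Delta\bx_{I_d})\big).
\]
This is an average of characters. For $j\le d-1$ it is non-negative, because the last argument is $\Delta\bx_{I_d}$. Assume that $\E K_j(\Delta\bx_{I_j})\ge\tau_{j-1}$, as is true for $j=1$. We use the lemma with the sets $I_{1,a}$ when $j=1$, and with the pieces of the relevant $I_{j,a}$ when $j\ge2$. It provides $J_j$, and a set of values $z_j$ of probability at least $\frac12\tau_{j-1}^{1/(2\ell)}$, for which
\[
\E K_{j+1}(\Delta\bx_{I_{j+1}})=\E K_j(z_j-\bx'_{J_j})\ge\tau_j.
\]

At the end we replace $I_d$ by $J_d$. This discards factors $g_{x_i}\in[0,1]$, and so does not decrease the expectation. Write $a_\chi^J(\mathbf z)=\E_{\mathbf z'}f_\chi(\mathbf z-\mathbf z')\ge0$. The choice of $J_j$ may depend on $z_1,\ldots,z_{j-1}$, so we sum over all choices to obtain
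\[
\sum_J\PP\big(a^J_\chi(\mathbf z)\ge\tau_{d-1}\big)\ge\prod_{j=1}^{d-1}\tfrac12\tau_{j-1}^{1/(2\ell)}\gg\lambda^{d/\ell}.
\]
Hence there is one $J$ for which the mean over $\Omega$ of the corresponding probability is some $p\gg\lambda^{d/\ell}$.

By H\"older's inequality in $\mathbf z$, the probability that $a^J_{\chi_\nu}(\mathbf z)\ge\tau_{d-1}$ for all $\nu$ has mean at least $p^t$ over $\Omega^t$. For a proportion at least $p^t/2$ of the tuples, we therefore have
\[
\E\prod_{\nu=1}^ta^J_{\chi_\nu}(\mathbf z)\ge\tfrac12p^t\tau_{d-1}^t\gg\lambda^{2t}.
\]
The left side equals $\E\prod_\nu\chi_\nu(T(\mathbf z-\mathbf z_\nu,\mathbf y_\nu))$, where the $\mathbf z_\nu$ are independent copies of $\mathbf z$, and the $\mathbf y_\nu$ are independent copies of $\Delta\bx_{J_d}$. Now $T(\mathbf z-\mathbf z_\nu,\mathbf y_\nu)$ differs from $T(\mathbf z,\mathbf y_\nu)$ by terms which each omit a block of $\mathbf z$. Lemma \ref{diff}, with $d-1$ blocks and values in $\C^{Rt}$, gives
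\[
\E\prod_{\nu=1}^tf_{\chi_\nu}(\Delta\mathbf z)\ge\Big(\E\prod_{\nu=1}^ta^J_{\chi_\nu}(\mathbf z)\Big)^{2^{d-1}}\gg\lambda^{2^dt}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm2}}

We use induction on $d$. All that we require from degree $d-1$ is the bound for $Q$, with any number of polynomials. When $d-1=1$, this is Lemma \ref{linear}.

We first choose the parameters. Put
\[
\kappa=2^{-d-1}\gamma,\qquad L=Rd/\kappa,\qquad D=R(dB+1),
\]
and let $c,C,t$ be given by Proposition \ref{prop}. Then put
\[
\varepsilon=\min\Big(\frac c{2L},\frac\kappa{C+2}\Big),\qquad h=\lceil2^dt/\varepsilon\rceil,\qquad k=4h,\qquad\ell=\lceil dt/\varepsilon\rceil.
\]
Choose $m_0\ge k$ so large that the bound for $Q$ holds for $m_0$-regular systems of $Rh$ polynomials of degree $d-1$, with $B+1$ in place of $B$. Finally put $m=\ell^2m_0$, and adopt the notation of Section 6. All constants below depend only on $d,R,B,\gamma$, and we may assume that $N$ is large.

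Every monomial of $\bF-T$ omits one of the blocks $\bx_{I_1},\ldots,\bx_{I_d}$. By Lemma \ref{diff}, we have $|\E\chi(\bF(\bx))|^\gamma\le b(\chi)^{2\kappa}$, with $b$ as in \eqref{defb}. On summing over dyadic values of $\lambda$, we see that it suffices to prove
\begin{equation}\label{goal}
\mu(\Omega)\ll\lambda^{-\kappa}N^{-Rd},\qquad\text{where }\Omega=\{b\ge\lambda\},\quad0<\lambda\le1.
\end{equation}
This is trivial if $\lambda<N^{-L}$ or $\mu(\Omega)=0$. We exclude these cases, so that
\begin{equation}\label{lam}
\lambda^\varepsilon\ge N^{-c/2}\ge N^{-1/8}.
\end{equation}

Take $J$ from Lemma \ref{tuples}, and for $i\in J_d$ put $U_i=T(\Delta\mathbf z,\mathbf e_i)$. These are integer vectors with coordinates $O(N^{dB})$, so all their values lie in a set $\mathcal U$ with $|\mathcal U|\le N^D$. By the choice of $h$ and $\ell$, there is a constant $0<c_1\le1$ such that a proportion $\gg\lambda^\varepsilon$ of the tuples in $\Omega^t$ satisfy
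\begin{equation}\label{good}
\E\prod_{i\in J_d}\prod_{\nu=1}^tg_{x_i}(\chi_\nu,U_i)\ge c_1\lambda^{\varepsilon h}.
\end{equation}
Fix such a tuple. With a small constant $c_2>0$, put
\[
\eta=\tfrac12c_1\lambda^\varepsilon,\qquad S=c_2\lambda^\varepsilon N^{R(d-1)},
\]
and
\[
\Theta_i=\{u\in\mathcal U:\ g_{x_i}(\chi_\nu,u)\ge\eta\text{ for }1\le\nu\le t\}.
\]
By \eqref{lam}, we have $S\ge1$ for large $N$. If $U_i\in\Theta_i$ for fewer than $2h$ of the $4h$ indices, then the product in \eqref{good} is at most $\eta^{2h}\le\frac12c_1\lambda^{\varepsilon h}$. Hence
\begin{equation}\label{many}
\PP(U_i\in\Theta_i\text{ for at least }2h\text{ indices }i)\ge\tfrac12c_1\lambda^{\varepsilon h}.
\end{equation}

We claim that some $\Theta_i$ has an $S$-spread subset. Suppose not. As long as at least $S$ elements of $\Theta_i$ remain, we can delete a hyperplane containing more than a proportion $N^{-1/4}$ of them. Since $|\Theta_i|\le N^D$, this stops within $N^{1/2}$ steps. Thus
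\[
\Theta_i\subseteq E_i\cup\mathcal H_i,
\]
where $|E_i|<S$ and $\mathcal H_i$ is a union of at most $N^{1/2}$ hyperplanes. The event in \eqref{many} implies that, for some $\mathcal I\subseteq J_d$ of size $h$, either $U_i\in E_i$ for all $i\in\mathcal I$, or $U_i\in\mathcal H_i$ for all $i\in\mathcal I$. Fix $\mathcal I$.

The vector $(U_i)_{i\in\mathcal I}$ is a system of $Rh$ forms of degree $d-1$ in the coordinates of $\Delta\mathbf z$, and it is $m_0$-regular by \eqref{rows}. These coordinates are independent integers of modulus at most $N^{B+1}$, and their atoms are at most $1/N$. The induction hypothesis gives
\begin{equation}\label{first}
\PP(U_i\in E_i\text{ for all }i\in\mathcal I)\ll S^hN^{-Rh(d-1)}=c_2^h\lambda^{\varepsilon h},
\end{equation}
with an implied constant independent of $c_2$.

Next fix one hyperplane $H_i$ from each $\mathcal H_i$. The probability that $\Delta\bx_{J_j}=0$ for some $2\le j\le d-1$ is at most $dN^{-m_0}\le dN^{-h}$. Fix non-zero values of these vectors. The linear map $\Delta\bx_{J_1}\mapsto(U_i)_{i\in\mathcal I}$ is then onto $\C^{Rh}$. Indeed, a linear relation between its coordinates, with coefficients $\xi_{r,i}$, would give a relation between the rows in \eqref{rows}, with coefficients $\xi_{r,i}\Delta x_{i_2}\cdots\Delta x_{i_{d-1}}$. The conditions $U_i\in H_i$ are therefore $h$ independent linear equations. By Lemma \ref{linear}, summed over at most $N^{h/2}$ choices of hyperplanes, and by \eqref{lam},
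\begin{equation}\label{second}
\PP(U_i\in\mathcal H_i\text{ for all }i\in\mathcal I)\ll N^{-h/2}\le N^{-1/4}\lambda^{\varepsilon h}.
\end{equation}
There are $O(1)$ choices of $\mathcal I$. If $c_2$ is small and then $N$ is large, \eqref{first} and \eqref{second} contradict \eqref{many}. This proves the claim.

By the pigeonhole principle, a single index $i$ serves for a proportion $\sigma\gg\lambda^\varepsilon$ of all tuples. By \eqref{lam}, we have $\eta,\sigma\ge N^{-c}$ for large $N$. Proposition \ref{prop}, with $Y=x_i$, now yields
\[
\mu(\Omega)\ll\eta^{-C}\sigma^{-1}S^{-1}N^{-R}\ll\lambda^{-(C+2)\varepsilon}N^{-Rd}.
\]
Since $(C+2)\varepsilon\le\kappa$, we have proved \eqref{goal}, and with it Theorem \ref{thm2}. \qed

\medskip

The bounds on the variables and coefficients were needed only to ensure that $|\mathcal U|\le N^D$ in \eqref{tail}, at each stage of the induction.

\section{Proof of Theorem \ref{thm3}}

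Let $N=|A|$, and let $X_1,\ldots,X_d$ be independent and uniform on $A$. For $\chi\in\Gamma$ and $v\in\C$, write $\chi^v(u)=\chi(vu)$. Put
\[
\varphi_j(\chi)=\E\chi(\Delta X_1\cdots\Delta X_j)\in[0,1].
\]
Define $s_1=1$ and $s_j=8s_{j-1}+1$, so that $j\le s_j\le8^j$. We show by induction that
\begin{equation}\label{moment}
\int\varphi_j^{s_j}\,d\mu\ll_jN^{-j}.
\end{equation}
For $j=1$ this is orthogonality.

Let $j\ge2$ and $r=s_{j-1}$. Let $X$ be the sum of $r$ independent copies of $\Delta X_1\cdots\Delta X_{j-1}$, and let $Y=X_j$. Then $Q(X)\le\int\varphi_{j-1}^r\,d\mu\ll N^{1-j}$. If $\varphi_j(\chi)\ge\delta\ge2/N$, H\"older's inequality gives
\[
\E\,\one_{\Delta Y\ne0}\,\chi(\Delta X\Delta Y)=\E\,\one_{\Delta Y\ne0}\,\varphi_{j-1}(\chi^{\Delta Y})^{2r}\ge\big(\varphi_j(\chi)-1/N\big)^{2r}\ge(\delta/2)^{2r}.
\]
Since $2(j-1)\ge j$, we deduce from \eqref{sc1} that $\mu\{\varphi_j\ge\delta\}\ll\delta^{-8r}N^{-j}$. We sum over dyadic values $\delta\ge2/N$. The remaining characters contribute $O(N^{-s_j})$ to the integral, and \eqref{moment} follows.

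Now let $\bx$ be uniform on $A^n$, and let $a_i\ne0$ be the coefficient of $x_{i,1}\cdots x_{i,d}$ in $F$. Apply Lemma \ref{diff} with the blocks $z_j=(x_{1,j},\ldots,x_{s,j})$. The $d$-linear part of $F$ is $\sum_ia_ix_{i,1}\cdots x_{i,d}$, so
\[
|\E\chi(F(\bx))|^{2^d}\le\prod_{i=1}^s\varphi_d(\chi^{a_i}).
\]
Each map $\chi\mapsto\chi^{a_i}$ preserves $\mu$, and $s/2^d\ge s_d$. By H\"older's inequality and \eqref{moment},
\[
Q(F(\bx))\le\int\varphi_d^{s/2^d}\,d\mu\ll_dN^{-d}.
\]
This is the assertion of Theorem \ref{thm3}. \qed

\end{document}
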